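\documentclass[10pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rc}{\mathsf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
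\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{\textbf{Asymptotically self-similar cluster formation\\ for the inelastic Boltzmann equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every dimension $d\ge2$ and every restitution coefficient $0<\rc<1$ we construct smooth periodic solutions of the inelastic Boltzmann equation with hard sphere kernel,
\[
\partial_tf+v\cdot\nabla_xf=Q(f,f),
\]
whose first singularity is an asymptotically self-similar cluster. The density diverges like $(T-t)^{-d}$ at a single point. After rescaling, the mean velocity converges to a self-similar Burgers shock profile, and the velocity distribution at the singular point converges to a homogeneous cooling state. No symmetry is needed: every small perturbation of our data produces this singularity after a correction in finitely many directions. When $\rc$ is close to $1$, the singularity is stable among data with the symmetries of the cube. Burgers dynamics has long been proposed as a mechanism for granular clustering. We prove that it can govern the kinetic equation up to the blowup time.
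\end{abstract}

\tableofcontents

\section{Introduction}
We consider the \emph{inelastic Boltzmann equation}
\begin{equation}\label{eq:boltz}
\partial_tf+v\cdot\nabla_xf=\frac1\ep Q(f,f)\quad\text{on }\T^d\times\R^d,\qquad f(0)=f_0\ge0,
\end{equation}
where $\T=\R/2\pi\mathbb Z$ and $d\ge2$. The Knudsen number $\ep>0$ can be set to one by replacing $f$ with $f/\ep$. The symmetric bilinear operator $Q$ acts in $v$ and is defined by
\begin{equation}\label{eq:Q}
\int Q(f,g)\psi\,dv=\frac12\iiint f(v)g(v_*)|v-v_*|\big(\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\big)\,d\sigma\,dv\,dv_*.
\end{equation}
Here $d\sigma$ is the uniform probability measure on $\mathbb S^{d-1}$, and
\[
v'=\frac{v+v_*}{2}+\frac{1-\rc}{4}(v-v_*)+\frac{1+\rc}{4}|v-v_*|\sigma,\qquad v_*'=v+v_*-v'.
\]
The constant $\rc\in(0,1)$ is the restitution coefficient. For $d=3$ this is exactly the collision operator of inelastic hard spheres, the basic kinetic model of a granular gas \cite{Vi,CHMR}. Collisions conserve mass and momentum and dissipate energy:
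\begin{equation}\label{eq:loss}
\int\big(|v'|^2+|v_*'|^2-|v|^2-|v_*|^2\big)\,d\sigma=-\kappa|v-v_*|^2,\qquad\kappa=\frac{1-\rc^2}{4}.
\end{equation}
The density, mean velocity and temperature are
\[
\rho=\int f\,dv,\qquad u=\frac1\rho\int vf\,dv,\qquad \Theta=\frac1{d\rho}\int|v-u|^2f\,dv.
\]
A gas at zero temperature moves by inertia, so $u$ solves the Burgers equation $\partial_tu+u\cdot\nabla u=0$, and $\rho$ becomes infinite at the first shock. At positive temperature, compression heats the gas while collisions cool it. We ask whether the Burgers singularity can survive this competition.

\subsection{Historical Study of Granular Clustering}
Goldhirsch and Zanetti \cite{GZ} observed that a freely cooling granular gas forms dense clusters. Nie, Ben-Naim and Chen \cite{NBC} proposed that clusters are the shocks of the Burgers equation, and Efrati, Livne and Meerson \cite{ELM} found flow by inertia in simulations of granular hydrodynamics. The review of Aranson and Tsimring \cite{AT} lists the validity of the Burgers description as an open question, especially in two and three dimensions.

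Most work on this question concerns hydrodynamic models. In one dimension Fouxon, Meerson, Assaf and Livne \cite{FMAL} found exact solutions with a different, isobaric, density blowup. Rozanova \cite{Ro} proved singularity formation for ideal granular hydrodynamics. Closest to our setting, Kolvin, Livne and Meerson \cite{KLM} argued by asymptotics and numerics that viscosity and heat conduction do not stop the collapse in dimensions above one.

For the kinetic equation, the spatially homogeneous theory was developed by Mischler, Mouhot and Rodriguez Ricard \cite{MMR,MM06,MM09}. Inhomogeneous solutions are known to be global near vacuum \cite{Al} and in nearly elastic, nearly homogeneous regimes \cite{ALT}; see \cite{Tr} for a heated gas. Jabin and Rey \cite{JR} derived pressureless gas dynamics in one dimension. Carrillo, Shu, Wang and Xu \cite{CSWX} studied blowup for a simplified one-dimensional model, using numerics and solutions of infinite mass.

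For elastic collisions, singular solutions were recently built on Euler implosions by Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG} for the Landau equation, and by Jiang, Shao, Wei, Zhang and Zhou \cite{JSW} for the cutoff Boltzmann equation. Both works need a kinetic exponent in $(\sqrt3,2]$, whereas hard spheres have exponent $1$. To our knowledge, no earlier work determines the rate and profile of a singularity of \eqref{eq:boltz} for data of finite mass.

\subsection{Burgers Profiles, Modulation, and Singularity Formation}
Our starting point is the work of Chickering, Moreno-Vasquez and Pandya \cite{CMP} on the fractal Burgers equation, which builds on \cite{CGM,BSV}. They show that the self-similar Burgers shock persists under a nonlocal term that decays in self-similar variables. Their proof controls the solution by its Taylor coefficients near the singular point, by weighted transport estimates elsewhere, and by a damped energy at top order. The remaining instabilities come from symmetries and are removed by modulation. We carry this scheme to phase space.

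We also borrow the following ideas. Oh and Pasqualotto \cite{OP} treated unstable Burgers profiles by a topological choice of Taylor coefficients. Fixing the modulation parameters through a Lyapunov--Perron correction follows Donninger \cite{Do}. The reduction of a uniformly contracting gas to a homogeneous one goes back to Nikol'skii \cite{Ni}. Our collision estimates are inelastic Povzner inequalities \cite{GPV}, used in polynomially weighted $L^1$ spaces as in \cite{GMM}.

\subsection{Summary of the Result}
\begin{theorem}
\textbf{(Informal Statement.)} For all $d\ge2$ and $0<\rc<1$, smooth data for \eqref{eq:boltz} can form a point of infinite density in finite time, at which the gas is asymptotically a self-similar Burgers flow. This behavior has finite codimension. For $\rc$ near $1$ it is stable under perturbations with cubic symmetry.
\end{theorem}
The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor:open}.

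\paragraph*{Compression and Cooling.}
The following heuristic explains the scales. Let $\tau$ be the time left before blowup. A Burgers flow which focuses in all $d$ directions has length scale $\tau^{3/2}$, velocity scale $\tau^{1/2}$ and density $\tau^{-d}$. Compression raises the thermal speed $c$ at the rate $1/\tau$, and collisions lower it at the rate $\rho c/\ep$. These balance at $c\sim\ep\tau^{d-1}$. The ratio of thermal speed to bulk speed is then $\ep\tau^{d-3/2}$, which tends to zero exactly when $d\ge2$. So thermal motion plays the part of the fractional Laplacian in \cite{CMP}. The collision operator stays at leading order, and the gas is not close to a local Maxwellian in general.

\paragraph*{Symmetry and Modulation.}
If $f$ solves \eqref{eq:boltz} and $T,\mu>0$, then
\begin{equation}\label{eq:symm}
f_{T,\mu}(t,x,v)=\mu^{-1}T^{-d}f(Tt,x,v/T)
\end{equation}
solves \eqref{eq:boltz} with $\ep/\mu$ in place of $\ep$. In addition, $Q$ commutes with velocity shifts that depend on $x$. These invariances produce modes which do not decay. For $\rc$ near $1$ there are no others. Under cubic symmetry we remove them by adjusting $T$, $\mu$ and finitely many Taylor coefficients of the Burgers flow.

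\section{Self-Similar Transformation, Initial Data, and Main Theorem}

We write $\jb{w}=(1+|w|^2)^{1/2}$. For functions $H$ on $\R^d$ and $f$ on $\T^d\times\R^d$, set
\[
|H|_k=\int|H|\jb{w}^k\,dw,\qquad |H|_{j,k}=\sum_{|\beta|\le j}|\partial^\beta H|_k,\qquad
\norm{f}_{n,k}=\sum_{|\gamma|\le n}\int_{\T^d}|\partial^\gamma_{x,v}f|_k\,dx.
\]
Let $X_{j,k}$ be the Banach space with norm $|\cdot|_{j,k}$, and let $\cS$ be the space of $f$ with all norms $\norm f_{n,k}$ finite. Nonnegative data in $\cS$ have a unique maximal solution in $\cS$ (Lemma \ref{lem:lwp}). Implicit constants in the main text never depend on $\ep$ or on time and position. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $|\cdot|\le1$ and to $0$ on $|\cdot|\ge2$. On $\T^d$, $|x|$ is the distance to the origin.

\subsection{The Burgers Flow and the Cooling State}
For $a\in\T^d$ and $0\le t<1$ put
\[
[a]^2=\sum_{i}(2-2\cos a_i)\asymp|a|^2,\qquad\tau=1-t,\qquad r=\tau+[a]^2,\qquad\eta=[a]^2/r.
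\]
We call a smooth field $U:\T^d\to\R^d$ \emph{focusing} if $U(0)=0$ and $W=\nabla U+I$ satisfies
\begin{equation}\label{eq:focus}
|W(a)|\lesssim[a]^2,\qquad\xi\cdot W(a)\xi\gtrsim[a]^2|\xi|^2\quad\text{for all }\xi\in\R^d.
\end{equation}
Then $U(a)=-a+\cC(a)+O(|a|^4)$, where $\cC$ is a monotone homogeneous cubic. The map $z\mapsto z+\cC(z)$ is a diffeomorphism of $\R^d$ with Lipschitz inverse, so the relation
\begin{equation}\label{eq:Psi}
y=-\Psi(y)-\cC(\Psi(y))
\end{equation}
defines a smooth field $\Psi$. It solves the self-similar Burgers equation $-\frac12\Psi+(\frac32y+\Psi)\cdot\nabla\Psi=0$. An example, checked in Appendix \ref{app:flow}, is
\begin{equation}\label{eq:example}
U=\nabla\varphi,\qquad\varphi(a)=3\prod_{i=1}^d\frac{2+\cos a_i}{3},\qquad\cC(a)=\frac16|a|^2a.
\end{equation}
In this case $\Psi$ is, along each line through the origin, a stable one-dimensional Burgers profile.

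The second ingredient is the homogeneous cooling state. We quote it from \cite[Theorem 1.1]{MM06} and \cite[Section 1.2 and Theorem 1.1(i),(iii)]{MM09}. The coefficient $d$ in \eqref{eq:G} is obtained from their normalization by dilating $w$.

\begin{theorem}[Mischler--Mouhot]\label{thm:MM}
Let $d\ge2$.
\begin{enumerate}[label=(\alph*)]
\item For every $\rc\in(0,1)$ there is a Schwartz function $G>0$ such that
\begin{equation}\label{eq:G}
Q(G,G)=d\,\dv(wG),\qquad\int G\,dw=1,\qquad\int wG\,dw=0.
\end{equation}
\item There is $\rc_*<1$ such that for $\rc_*\le\rc<1$ the profile $G$ is unique, hence radial, and linearly stable. In particular, with
\begin{equation}\label{eq:L}
\cL H=2Q(G,H)-d\,\dv(wH),
\end{equation}
one has $e^{s\cL}H\to0$ in $L^1$ as $s\to\infty$ for every $H\in C_c^\infty$ with zero mass and momentum.
\end{enumerate}
\end{theorem}
We fix one such $G$. Part (b) is used only for Corollary \ref{cor:open}.

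\subsection{The Self-Similar Transformation}
Given a focusing field $U$, set
\[
X(t,a)=a+tU(a),\qquad A=\nabla_aX=\tau I+tW,\qquad J=\det A,\qquad M=\nabla U\,A^{-1}.
\]
By Appendix \ref{app:flow}, $X(t,\cdot)$ is a diffeomorphism of $\T^d$ for $t<1$, and
\begin{gather}
|\partial_a^\alpha A^{-1}|+|\partial_a^\alpha M|\lesssim r^{-1-|\alpha|/2},\qquad J\asymp r^d,\qquad|\partial_a^\alpha J^{-1}|\lesssim r^{-d-|\alpha|/2},\label{eq:coef}\\
rM=-I+O(\eta),\qquad r\asymp\tau+|X|^{2/3}.\label{eq:geom}
\end{gather}
We make the ansatz
\begin{equation}\label{eq:ansatz}
x=X(t,a),\qquad v=U(a)+\ep\zeta,\qquad f(t,x,v)=\ep^{-d}J^{-1}g(t,a,\zeta).
\end{equation}
Then $f\,dx\,dv=g\,da\,d\zeta$, and free flight reads $\dot a=\ep A^{-1}\zeta$, $\dot\zeta=-M\zeta$. Thus \eqref{eq:boltz} becomes
\begin{equation}\label{eq:g}
(\cT_0+\ep\cT_1)g=J^{-1}Q(g,g),\qquad\cT_0g=\partial_tg-\dv_\zeta(M\zeta g),\qquad\cT_1g=\dv_a(A^{-1}\zeta g).
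\end{equation}
The natural scales are $a\sim r^{1/2}$ and $\zeta\sim r^{d-1}$. For $\gamma=(\alpha,\beta)$ we define the \emph{self-similar derivative}
\begin{equation}\label{eq:D}
D^\gamma g(t,a,w)=r^{d(d-1)}\,r^{|\alpha|/2+(d-1)|\beta|}\,(\partial_a^\alpha\partial_\zeta^\beta g)(t,a,r^{d-1}w).
\end{equation}
The first factor is the Jacobian of $\zeta=r^{d-1}w$. The norm $|D^\gamma g|_k$ is taken in $w$ and is a function of $(t,a)$. At $a=0$ we use the self-similar time $s=-\log\tau$. There $M=-I/\tau$ and $J=\tau^d$, so the equation $\cT_0g=J^{-1}Q(g,g)$ becomes
\[
\partial_sH=Q(H,H)-d\,\dv(wH),\qquad H=D^0g|_{a=0}.
\]
By \eqref{eq:G}, $G$ is a steady state.

\subsection{Initial Data and Main Theorem}
Our data have the form
\begin{equation}\label{eq:data}
f_0(x,v)=\ep^{-d}\,(g_0+\Xi)\Big(x,\frac{v-U(x)}{\ep}\Big),\qquad 0\le g_0\in\cS,\qquad\norm{g_0-\bar g_0}_{N,3}\le\ep.
\end{equation}
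Here $\bar g_0$ is a fixed reference function, $g_0$ is otherwise arbitrary, and $\Xi$ is a correction.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $0<\rc<1$, and let $U$ be focusing. There exist $N\in\mathbb N$, $\ep_0>0$, a positive $\bar g_0\in\cS$ and a finite-dimensional space $\mathcal V\subset C_c^\infty(\T^d\times\R^d)$ with the following property. For every $0<\ep\le\ep_0$ and every $g_0$ as in \eqref{eq:data} there is $\Xi\in\mathcal V$, of size $O(\ep)$, such that $f_0\ge0$ and the solution of \eqref{eq:boltz} satisfies:
\begin{enumerate}[label=(\roman*)]
\item $f\in C^1([0,1);\cS)$, and its lifespan is exactly $1$.
\item The blowup occurs only at $x=0$. For each $x_0>0$, $f$ is bounded in $C^1(\{|x|\ge x_0\}\times\R^d)$ uniformly in $t<1$.
\item For all $t<1$ and $x\in\T^d$,
\[
\rho(t,x)\asymp\big(\tau+|x|^{2/3}\big)^{-d},\qquad\Theta(t,x)\lesssim\ep^2\big(\tau+|x|^{2/3}\big)^{2d-2}.
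\]
\item As $t\to1$, locally uniformly in $y\in\R^d$,
\[
\tau^{-1/2}u(t,\tau^{3/2}y)\to\Psi(y),\qquad\tau^d\rho(t,\tau^{3/2}y)\to\det(-\nabla\Psi(y)).
\]
\item As $t\to1$, $\ \ep^d\tau^{d^2}f(t,0,\ep\tau^{d-1}w)\to G(w)$ in $L^1\cap L^\infty(\R^d)$.
\item $u$ is bounded in $C^{1/3}(\T^d)$ for $t<1$, and is unbounded in every higher H\"older norm.
\end{enumerate}
\end{theorem}

We say that $U$ and $g_0$ have \emph{cubic symmetry} if $U(Ra)=RU(a)$ and $g_0(Ra,R\zeta)=g_0(a,\zeta)$ for all signed permutation matrices $R$. The field \eqref{eq:example} has it. In this class, weak inelasticity makes the correction unnecessary.

\begin{corollary}\label{cor:open}
Let $\rc_*\le\rc<1$ and let $U$ be focusing with cubic symmetry. There exist $N$ and $\ep_0$ such that the following holds for $\ep\le\ep_0$. Take any datum \eqref{eq:data} with $\bar g_0=G$, $\Xi=0$ and $g_0$ of cubic symmetry. Then the solution blows up at a time $T=1+O(\ep^2)$. Moreover there are $\mu=1+O(\ep)$ and a focusing field $U_*=U+O(\ep^2)$ such that $f_{T,\mu}$ satisfies (i)--(vi), with $(U_*,\ep/\mu)$ in place of $(U,\ep)$.
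\end{corollary}

Both results are proved in Section \ref{sec:proof}.

\section{The Approximate Solution}\label{sec:approx}
We first solve \eqref{eq:g} without the term $\ep\cT_1$. Away from $a=0$ the compression is anisotropic, so this solution need not stay near $G$.

\subsection{The Linearized Operator}
\begin{lemma}\label{lem:spec}
For each $k\ge3$ there is $j_0(k)\ge1$ such that for $j\ge j_0(k)$ the operator $\cL$ generates a strongly continuous semigroup on $X_{j,k}$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The spectrum in the closed right half-plane consists of finitely many eigenvalues of finite algebraic multiplicity. The associated projection $\Pi_0$ does not depend on $(j,k)$, its range consists of Schwartz functions, and $e^{s\cL}$ decays exponentially on its kernel.
\item If $\partial_sH=(\cL-\lambda)H+S$ with $\lambda\ge0$, then for $0\le b\le1$,
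\[
\int_0^\infty e^{bs}|H|_{j,k+1}\,ds\lesssim|H(0)|_{j,k}+\int_0^\infty e^{bs}\big(|H|_{j,k}+|S|_{j,k}\big)\,ds.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:lwp} and density we may work with Schwartz solutions. Apply $\partial^\beta$ to the equation in (b) and test against $\sgn(\partial^\beta H)\jb w^k$. The commutator with the drift gives $-d|\beta|\partial^\beta H$. For $k\ge2$, Lemma \ref{lem:Q} yields
\[
\frac{d}{ds}|\partial^\beta H|_k+c|\partial^\beta H|_{k+1}\le(K_k-d|\beta|)|\partial^\beta H|_k+C|H|_{|\beta|-1,k+1}+|\partial^\beta S|_k.
\]
Here $K_k$ does not depend on $\beta$, and the middle term on the right is absent for $\beta=0$. Let $\mathcal N(H)=\sum_{|\beta|\le j}\delta^{|\beta|}|\partial^\beta H|_k$, with $\delta$ so small that the middle terms are absorbed on the left. We obtain
\[
\frac{d}{ds}\mathcal N(H)+c|H|_{j,k+1}\lesssim|H|_{j,k}+|S|_{j,k}.
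\]
This gives the semigroup for all $j\ge0$ and $k\ge2$, and it gives (b).

If $dj\ge K_k$, the first term on the right may be replaced by $|H|_{j-1,k}$, and then by $|H|_{j-1,k-1}$ using Young's inequality. For $k\ge3$ it follows that
\[
|e^{s\cL}H|_{j,k}\le Ce^{-cs}|H|_{j,k}+Ce^{Cs}|H|_{j-1,k-1}.
\]
The embedding $X_{j,k}\subset X_{j-1,k-1}$ is compact. Hennion's theorem \cite{He} says that such an inequality bounds the essential spectral radius of $e^{\cL}$ by $e^{-c}<1$. The semigroup is therefore quasi-compact, and \cite[Theorem V.3.7]{EN} gives the finite spectrum and the exponential decay in (a).

Finally, let $X'\subset X$ be two of these spaces, with projections $\Pi_0'$ and $\Pi_0$. Generalized eigenfunctions in $X'$ are generalized eigenfunctions in $X$, and orbits which decay exponentially in $X'$ do so in $X$. Hence $\Pi_0=\Pi_0'$ on $X'$. The ranges agree because $X'$ is dense and the rank is finite. So the range lies in every $X_{j,k}$.
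\end{proof}

For $\lambda\ge0$, let $\Pi_\lambda$ and $\Pi_\lambda^+$ be the spectral projections for the eigenvalues with real part $\ge\lambda$ and $>\lambda$, respectively. By density there is a linear map $\mathcal R:\Ran\Pi_0\to C_c^\infty$ with $\Pi_0\mathcal R=I$. The semigroup conserves mass and multiplies momentum by $e^{ds}$. Thus the mass vanishes on all spectral subspaces except that of the eigenvalue $0$, and the momentum on all except that of the eigenvalue $d$. It follows that $\Pi_\lambda^+$ and $\mathcal R$ preserve the condition of zero mass and momentum.

The invariances of $Q$ give explicit eigenfunctions. Differentiating \eqref{eq:G} in $w_i$, and differentiating the family of steady states $\mu^{d+1}G(\mu w)$ in $\mu$, we find
\begin{equation}\label{eq:modes}
\cL\,\partial_iG=d\,\partial_iG,\qquad\cL\big(G+\dv(wG)\big)=0.
\end{equation}
Suppose $\rc\ge\rc_*$, and let $H\in C_c^\infty$ have zero mass and momentum. By Theorem \ref{thm:MM}(b), $e^{s\cL}\Pi_0H\to0$ in $L^1$, which forces $\Pi_0H=0$. So $\Pi_0$ has rank $d+1$, and
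\begin{equation}\label{eq:rank}
\Ran\Pi_0=\operatorname{span}\{G+\dv(wG),\,\partial_1G,\dots,\partial_dG\}\qquad\text{if }\rc\ge\rc_*.
\end{equation}

\subsection{Construction and Bounds}
\begin{lemma}\label{lem:gbar}
There is a positive $\bar g_0\in\cS$ such that the solution of
\begin{equation}\label{eq:gbar}
\cT_0\bar g=J^{-1}Q(\bar g,\bar g),\qquad\bar g(0)=\bar g_0,
\end{equation}
exists on $[0,1)$, is nonnegative, has unit mass and zero momentum for every $(t,a)$, and satisfies $D^0\bar g|_{a=0}=G$. For all $k$, $\gamma$ and $\theta>0$,
\begin{equation}\label{eq:gbar-bounds}
|D^0\bar g|_k\le C_k,\qquad|D^\gamma\bar g|_k\le C_{\gamma,k,\theta}\,r^{-\theta}.
\end{equation}
If $\rc\ge\rc_*$, then $\bar g_0=G$. In that case the constants are uniform over fields $U$ which are bounded in $C^\infty$ and satisfy \eqref{eq:focus} uniformly.
\end{lemma}

\begin{proof}
\textbf{(Taylor coefficients at $a=0$).} Call a function of $(s,w)$ \emph{tempered} if each norm $|\cdot|_{j,k}$ is $O(e^{\theta s})$ for every $\theta>0$. Take $\bar H_0=G$. For $\alpha\ne0$, equation \eqref{eq:gbar} requires $\bar H_\alpha=D^{(\alpha,0)}\bar g|_{a=0}$ to solve
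\[
\partial_s\bar H_\alpha=(\cL-\lambda)\bar H_\alpha+\bar S_\alpha,\qquad\lambda=|\alpha|/2.
\]
By \eqref{eq:coef}, $\bar S_\alpha$ is a sum of terms $\dv(B(s)w\bar H_{\alpha'})$ and $c(s)Q(\bar H_{\alpha'},\bar H_{\alpha''})$, with $B$ and $c$ bounded and $|\alpha'|,|\alpha''|<|\alpha|$. Assume that the lower coefficients are tempered and have zero momentum. Then $\bar S_\alpha$ is tempered, with zero mass and momentum. Choose
\[
\bar H_\alpha(0)=\psi_\alpha:=-\mathcal R\int_0^\infty e^{-s(\cL-\lambda)}\Pi_\lambda^+\bar S_\alpha(s)\,ds.
\]
Then $\Pi^+_\lambda\bar H_\alpha(s)=-\int_s^\infty e^{(s-s')(\cL-\lambda)}\Pi_\lambda^+\bar S_\alpha\,ds'$ is tempered. On $\ker\Pi_\lambda^+$ the semigroup $e^{s(\cL-\lambda)}$ grows at most polynomially. So $\bar H_\alpha$ is tempered, and it has zero mass and momentum. This completes the induction.

Only finitely many $\psi_\alpha$ are nonzero, since $\Pi_\lambda^+=0$ for large $\lambda$. If $\rc\ge\rc_*$ they all vanish. Put
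\[
\bar g_0(a,\zeta)=G(\zeta)+\chi(a/\ell_0)\sum_{\alpha\ne0}\frac{a^\alpha}{\alpha!}\psi_\alpha(\zeta).
\]
This is positive for small $\ell_0$, because $G>0$ and the $\psi_\alpha$ have compact support. Let $\bar g$ be the solution given by Lemma \ref{lem:lwp}. Its mass stays $1$ and its momentum stays $0$. By uniqueness, its Taylor coefficients at $a=0$ are the $\bar H_\alpha$.

\medskip\noindent\textbf{(Moments).} By \eqref{eq:L1id}, \eqref{eq:wder} and Lemma \ref{lem:Q}(b),
\begin{align*}
r\partial_t|D^0\bar g|_2&\le C|D^0\bar g|_2-c|D^0\bar g|_3,\\
r\partial_t|D^0\bar g|_k&\le C|D^0\bar g|_2|D^0\bar g|_k-c|D^0\bar g|_{k+1}\qquad(k\ge3).
\end{align*}
Jensen's inequality gives $|D^0\bar g|_{k+1}\ge|D^0\bar g|_k^{1+1/k}$. The first bound in \eqref{eq:gbar-bounds} follows, first for $k=2$ and then for all $k$.

\medskip\noindent\textbf{(A rough growth bound).} Write $\gamma'\prec\gamma$ if $|\gamma'|\le|\gamma|$ and $2|\alpha'|+|\beta'|<2|\alpha|+|\beta|$. For $\gamma\ne0$, apply $\partial^\gamma$ to \eqref{eq:gbar}. Use \eqref{eq:coerc} for the term $2Q(\bar g,\partial^\gamma\bar g)$, and \eqref{eq:C1}, \eqref{eq:C3} for the others. This gives
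\[
r\partial_t|D^\gamma\bar g|_k\lesssim\sum_{|\beta'|=|\beta|}|D^{(\alpha,\beta')}\bar g|_k+\Big(\sum_{\gamma'\prec\gamma}|D^{\gamma'}\bar g|_{k+1}\Big)^2.
\]
We use Gr\"onwall's inequality and induction on $2|\alpha|+|\beta|$. For each $(\gamma,k)$ we get a constant $C$ such that, for $t_1\le t$,
\begin{equation}\label{eq:rough}
|D^\gamma\bar g|_k(t,a)\le C\Big(\frac{r(t_1,a)}{r(t,a)}\Big)^{C}\Big(\sum_{|\gamma'|\le|\gamma|}|D^{\gamma'}\bar g|_{C}(t_1,a)\Big)^{C}.
\end{equation}
Taking $t_1=0$ shows that $|D^\gamma\bar g|_k\lesssim r^{-C}$ everywhere.

\medskip\noindent\textbf{(Near the origin).} Fix $0<\nu<1$. We claim that
\begin{equation}\label{eq:core}
|D^\gamma\bar g|_k\lesssim\tau^{-\nu}\qquad\text{on the cube }|a|_\infty\le\tau^{1/2+\nu}.
\end{equation}
On this cube $r\asymp\tau$. Each label $a$ with $|a|_\infty\le1$ belongs to it during an initial interval of time. The quantity $q=|a|\tau^{-(1+\nu)/2}$ satisfies there
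\[
q\lesssim\tau^{\nu/2},\qquad q\lesssim|a|^{\nu/(1+2\nu)},\qquad r\partial_tq\ge q/2.
\]
Let $P$ be the Taylor polynomial of $\bar g$ in $a$ at $0$, of a large degree $n$. Since the $\bar H_\alpha$ are tempered,
\[
|D^\gamma P|_k\lesssim\tau^{-\nu/4},\qquad|D^0P|_{k+1}\le C_k+C_{n,k,\nu}\,q.
\]
The residual $F=\cT_0P-J^{-1}Q(P,P)$ vanishes at $a=0$ together with its $a$-derivatives up to order $n$. Derivatives of order $n+1$ annihilate $\partial_tP$. So Taylor's formula and \eqref{eq:coef} give $r|D^0F|_k\lesssim q^{n+1}$. The remainder $R=\bar g-P$ solves
\[
\cT_0R=J^{-1}\big(2Q(\bar g,R)-Q(R,R)\big)-F.
\]
If $|a|$ is small, depending on $n,k,\nu$, then $q$ is small during the whole interval. Then $|D^0R|_{k+1}$ is bounded independently of $n$, and \eqref{eq:coerc} and Lemma \ref{lem:Q}(a) give
\[
r\partial_t|D^0R|_k\le K'_k|D^0R|_k+Cq^{n+1},
\]
with $K_k'$ independent of $n$. At $t=0$ we have $|D^0R|_k\lesssim q^{n+1}$. For $n>2K_k'$ we conclude that $|D^0R|_k\lesssim q^{n+1}\lesssim\tau^{n\nu/2}$. The bound $|D^0R|_k\lesssim\tau^{n\nu/2}$ also holds for the remaining labels in the cube, since for them $\tau\gtrsim1$.

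Let $m_i$ be the supremum over the cube of $\sum_{|\gamma|\le i}|D^\gamma R|_k$. Comparing a derivative in $a$ or $w$ with a difference quotient gives
\[
m_{i+1}\lesssim\ell^{-1}m_i+\ell\, m_{i+2}\qquad\text{for }0<\ell\le\tau^\nu.
\]
By \eqref{eq:rough}, $m_{i+2}\lesssim\tau^{-C}$ with an exponent independent of $n$. Starting from $m_0\lesssim\tau^{n\nu/2}$ and iterating, we get $m_i\lesssim1$ for any fixed $i$ once $n$ is large. Together with the bound on $P$, this proves \eqref{eq:core}.

\medskip\noindent\textbf{(Away from the origin).} If $|a|_\infty>1$ then $r\asymp1$, and \eqref{eq:rough} suffices. Otherwise, suppose that $a$ left the cube at a time $t_1<t$. With $\tau_1=1-t_1$,
\[
\tau_1^{1+2\nu}\lesssim r(t,a)\le r(t_1,a)\lesssim\tau_1.
\]
Now \eqref{eq:rough} and \eqref{eq:core} give $|D^\gamma\bar g|_k\lesssim\tau_1^{-3C\nu}\lesssim r^{-3C\nu}$. The exponent $C$ does not depend on $\nu$, so we may take $\nu\le\theta/(3C)$.

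When $\bar g_0=G$, the field $U$ entered only through the constants in \eqref{eq:coef} and \eqref{eq:geom}. This gives the stated uniformity.
\end{proof}

\section{Bootstraps: The Assumption and Its Consequences}\label{sec:boot}
Let $g$ solve \eqref{eq:g} and put $h=g-\bar g$. Then
\begin{equation}\label{eq:h}
(\cT_0+\ep\cT_1)h=2J^{-1}Q(\bar g,h)+J^{-1}Q(h,h)-\ep\cT_1\bar g.
\end{equation}

\subsection{The Bootstrap Assumption}
We use constants chosen in the order
\[
K,\quad N_0,\quad N,\quad b,\quad L,\quad\theta,\quad\delta,\quad\ell,\quad\ep_0.
\]
The constant $K$ appears in \eqref{eq:sum} and depends only on $d$, $\rc$, $U$ and $\sup|D^0\bar g|_4$. We take an integer $N_0\ge\max\{2K,2d,j_0(3)\}$. Lemma \ref{lem:Lambda} provides $b\in(0,\frac1{10}]$. The numbers $L,\delta,\ell$ are fixed in the proof of Lemma \ref{lem:energy}. We set
\begin{equation}\label{eq:const}
N=2N_0+d+1,\qquad\theta=\frac{b}{8(N+L)}.
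\end{equation}
Define
\[
\Gamma=[a]^2+\ell^2r^{1+2\theta},\qquad\Phi=r^{-d/2-b}\Big(\frac r\Gamma\Big)^L.
\]
For small $\ell$ we have $\Gamma\le2r$, and therefore
\begin{equation}\label{eq:Phi}
r^{-d/2-b}\lesssim\Phi\lesssim r^{-d/2-5b/4}.
\end{equation}
The \emph{Taylor region} is the set $[a]^2\le\ell^2r^{1+2\theta}$. Outside it, the factor $(r/\Gamma)^L$ decreases rapidly in time and supplies damping. Put
\begin{gather*}
\hh_{\gamma,k}=\delta^{2|\alpha|+|\beta|}\,r^{\theta|\gamma|}\,|D^\gamma h|_k,\qquad\hh_k=\sum_{|\gamma|\le N}\hh_{\gamma,k},\\
E(t)=\int_{\T^d}\Phi\,\hh_3\,da,\qquad\cD(t)=\int_{\T^d}\frac\Phi r\,\hh_4\,da,\qquad\cZ(t)=\sup_{[0,t]}E+\int_0^t\cD\,dt'.
\end{gather*}
The factor $r^{\theta|\gamma|}$ offsets the loss in \eqref{eq:gbar-bounds}. Note that $E(0)\lesssim\norm{h(0)}_{N,3}$. Our bootstrap assumption is
\begin{equation}\label{eq:boot}
\cZ(t)\le\ep^{1/2}.
\end{equation}

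\subsection{Pointwise Bounds and Taylor Coefficients}
The function $\sqrt r$ is Lipschitz in $a$, so $r$ varies by a bounded factor on cubes of side $c\sqrt r$. We apply the embedding $W^{d,1}\subset L^\infty$ on such a cube and integrate in $\zeta$. By \eqref{eq:Phi} and $N\theta\le b/8$,
\begin{equation}\label{eq:sob}
|D^\gamma h|_3\lesssim r^{7b/8}E,\qquad|D^\gamma h|_4\lesssim r^{1+7b/8}\cD\qquad\text{for }|\gamma|\le N-d.
\end{equation}

Collect the Taylor coefficients of $h$ at the origin in
\[
\bH=(H_\alpha)_{|\alpha|\le N_0},\qquad H_\alpha(s)=D^{(\alpha,0)}h|_{a=0},\qquad|\bH|_k=\sum_{|\alpha|\le N_0}|H_\alpha|_{2N_0-|\alpha|,k}.
\]
Differentiating \eqref{eq:h} at $a=0$ gives the triangular system
\begin{equation}\label{eq:jets}
\partial_sH_\alpha=\Big(\cL-\frac{|\alpha|}2\Big)H_\alpha+\sum_{|\alpha'|<|\alpha|}\cK_{\alpha\alpha'}(s)H_{\alpha'}+S_\alpha.
\end{equation}
The linear operators $\cK_{\alpha\alpha'}$ collect the terms of $\cT_0h-2J^{-1}Q(\bar g,h)$ in which a derivative falls on $M$, $J^{-1}$ or $\bar g$. By \eqref{eq:coef}, \eqref{eq:gbar-bounds} and Lemma \ref{lem:Q}(a),
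\begin{equation}\label{eq:K}
|\cK_{\alpha\alpha'}(s)H|_{j,3}\le C_{j,\nu}\,e^{\nu s}|H|_{j+1,4}\qquad\text{for every }\nu>0.
\end{equation}
The forcing $\bS=(S_\alpha)$ is
\[
S_\alpha=\tau D^{(\alpha,0)}\big(J^{-1}Q(h,h)-\ep\cT_1\bar g-\ep\cT_1h\big)\big|_{a=0}.
\]
Its norm $|\bS|_3$ involves derivatives of order at most $2N_0+1=N-d$. So \eqref{eq:C2}, \eqref{eq:C3}, \eqref{eq:gbar-bounds} and \eqref{eq:sob} give
\begin{equation}\label{eq:S}
|\bS|_3\lesssim\ep\tau^{1/4}+(\ep+E)\,\tau^{1+3b/2}\,\cD.
\end{equation}

\subsection{The Top Order Energy Estimate}
\begin{lemma}\label{lem:energy}
The constants $L,\delta,\ell$ can be chosen so that, as long as $t<1$ and the solution exists,
\begin{equation}\label{eq:energy}
\frac{dE}{dt}+c\,\cD\lesssim\tau^{-1-5b/4}|\bH|_3+\ep\tau^{-3/4}+(\ep+E)\cD.
\end{equation}
\end{lemma}

\begin{proof}
Apply $\partial^\gamma$ to \eqref{eq:h} and use \eqref{eq:L1id} with the weight
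\[
m=\delta^{2|\alpha|+|\beta|}\,r^{\theta|\gamma|+|\alpha|/2+(d-1)|\beta|}\,\Phi\,\jb w^3.
\]
We estimate the resulting terms in turn.

\medskip\noindent\textbf{(The weight).} Since $\partial_tr=-1$ and $2\theta L\le1$,
\[
r\partial_t\log\Phi=\frac d2+b-L+L(1+2\theta)\frac{\ell^2r^{1+2\theta}}{\Gamma}\le\frac d2+2-L\frac{[a]^2}{\Gamma}.
\]
With \eqref{eq:wder} and $d\ge2$ this gives
\[
r(\partial_t-M\zeta\cdot\nabla_\zeta)\log m\le C-\frac{|\gamma|}{2}-L\frac{[a]^2}\Gamma,
\]
where $C$ depends only on $d$ and $U$. Moreover $|\nabla_a\log m|\lesssim r^{-1/2-\theta}$, so
\[
\ep r\,|A^{-1}\zeta\cdot\nabla_a\log m|\lesssim\ep r^{d-3/2-\theta}\jb w\lesssim\ep\jb w.
\]
This last term contributes $O(\ep\cD)$.

\medskip\noindent\textbf{(Linear terms).} The term $2J^{-1}Q(\bar g,\partial^\gamma h)$ is bounded by \eqref{eq:coerc}, with constants independent of $\gamma$. It provides the negative term $-c\,\hh_{\gamma,4}$. The other terms of $\partial^\gamma(2J^{-1}Q(\bar g,h))$ contain $\partial^{\gamma'}h$ with $\gamma'\prec\gamma$. They are bounded by \eqref{eq:C3}, because $r^{\theta|\gamma''|}|D^{\gamma''}\bar g|_4\lesssim1$ for every $\gamma''$. The commutator with $\cT_0$ is given by \eqref{eq:C1}. By \eqref{eq:C2}, the commutator with $\ep\cT_1$ contributes $O(\ep\cD)$.

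\medskip\noindent\textbf{(Nonlinear term and source).} By \eqref{eq:C3}, the nonlinear term is bounded by integrals of $\Phi r^{-1}\hh_{\gamma',4}\hh_{\gamma'',3}$ with $|\gamma'|+|\gamma''|\le N$. One of the two indices has length at most $N-d$. Applying \eqref{eq:sob} to that factor gives $O(E\cD)$. By \eqref{eq:C2}, \eqref{eq:gbar-bounds} and \eqref{eq:Phi}, the source contributes at most a constant times
\[
\ep\int\Phi\,r^{-1/2-\theta}\,da\lesssim\ep\int r^{-d/2-3/4}\,da\lesssim\ep\tau^{-3/4}.
\]

Now sum over $|\gamma|\le N$. Each term with $\gamma'\prec\gamma$ gains a factor $\delta$, and we obtain
\begin{equation}\label{eq:sum}
\begin{aligned}
\frac{dE}{dt}\le{}&\int\frac\Phi r\bigg[\sum_{|\gamma|\le N}\Big(K-\frac{|\gamma|}2\Big)\hh_{\gamma,3}+\Big(C_N\eta-L\frac{[a]^2}\Gamma\Big)\hh_3-(2c_0-C_{N,\theta}\delta)\hh_4\bigg]da\\
&+C(\ep+E)\cD+C\ep\tau^{-3/4}.
\end{aligned}
\end{equation}
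Here $K$ and $c_0>0$ are independent of all later constants, and $C_N$ comes only from \eqref{eq:C1}. Choose $L=2C_N+2K$, which determines $\theta$. Then choose $\delta=\min\{1,c_0/C_{N,\theta}\}$.

\medskip\noindent\textbf{(Outside the Taylor region).} Since $\eta\le2[a]^2/\Gamma$, the coefficient of $\hh_3$ in the second term of the bracket is at most $-2K[a]^2/\Gamma\le0$. Outside the Taylor region it is at most $-K$. There the whole bracket is at most $-c_0\hh_4$.

\medskip\noindent\textbf{(Inside the Taylor region).} Since $N_0\ge2K$, the bracket is at most $K\sum_{|\gamma|\le N_0}\hh_{\gamma,3}-c_0\hh_4$. For small $\ell$, the Taylor region lies in the cube $B$ of side $\varsigma=8\ell\tau^{1/2+\theta}$ centered at $0$. On $B$ we have $\tau\le r\le2\tau$, and $\Phi$ varies by a factor independent of $\ell$. The mean value theorem and $W^{d,1}\subset L^\infty$ give, for any smooth $F$,
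\[
\int_B|F|\,da\le|B|\,|F(0)|+C\sum_{i=1}^{d+1}\varsigma^i\int_B|\nabla_a^iF|\,da.
\]
Apply this to $\partial^\gamma h$ for $|\gamma|\le N_0$ and integrate in $\zeta$. Each factor $\varsigma\nabla_a$ is $O(\ell)$ times one of the weighted derivatives in $\hh_3$, and $N_0+d+1\le N$. Hence
\[
K\int_B\frac\Phi r\sum_{|\gamma|\le N_0}\hh_{\gamma,3}\,da\le C\tau^{-1-5b/4}|\bH|_3+C_*\ell\,\cD,
\]
with $C_*$ independent of $\ell$. We choose $\ell$ so that $C_*\ell\le c_0/2$.
\end{proof}

\section{Bootstraps: Closing the Estimates at the Origin}\label{sec:close}
By Lemma \ref{lem:energy}, it remains to make $\bH$ decay. This imposes finitely many conditions, which take values in
\[
\cU=\prod_{|\alpha|\le N_0}\Ran\Pi_{|\alpha|/2}.
\]

\subsection{The Unstable Modes}
In the next lemma, \eqref{eq:jets} is a linear system with a given forcing.

\begin{lemma}\label{lem:Lambda}
There is $b\in(0,\frac1{10}]$, depending only on $\cL$ and $N_0$, with the following property. Let $\bH^0$ and $\bS$ make the right side of \eqref{eq:Lambda} finite. Then there is a unique $\Lambda=\Lambda(\bH^0,\bS)\in\cU$ for which the solution of \eqref{eq:jets} with datum $\bH^0-\Lambda$ makes the left side finite, and
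\begin{equation}\label{eq:Lambda}
|\Lambda|+\int_0^\infty e^{5bs/4}|\bH|_4\,ds\lesssim|\bH^0|_3+\int_0^\infty e^{3bs/2}|\bS|_3\,ds.
\end{equation}
The map $\Lambda$ is linear, and $\Lambda(p,0)=p$ for $p\in\cU$.
\end{lemma}

\begin{proof}
For $0\le i\le N_0$ put $j_i=2N_0-i\ge j_0(3)$. By Lemma \ref{lem:spec}(a) we can choose $b$ so that, for each $i$, the norm of $e^{s(\cL-i/2)}$ on $\ker\Pi_{i/2}\subset X_{j_i,3}$ is $O(e^{-2bs})$. On $\Ran\Pi_{i/2}$, the backward flow $e^{-s(\cL-i/2)}$ grows at most polynomially. Put $b_i=\frac32b-\frac{i}{4N_0}b$.

We show by induction on $i=|\alpha|$ that $|\Lambda_\alpha|+\int e^{b_is}|H_\alpha|_{j_i,4}\,ds$ is bounded by the right side of \eqref{eq:Lambda}. Let $\widetilde S_\alpha=S_\alpha+\sum\cK_{\alpha\alpha'}H_{\alpha'}$. The induction hypothesis and \eqref{eq:K}, with $\nu=b/(4N_0)$, bound $\int e^{b_is}|\widetilde S_\alpha|_{j_i,3}\,ds$. Define
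\begin{equation}\label{eq:LP}
\Lambda_\alpha=\Pi_{i/2}H^0_\alpha+\int_0^\infty e^{-s(\cL-i/2)}\Pi_{i/2}\widetilde S_\alpha\,ds.
\end{equation}
With this choice,
\[
\Pi_{i/2}H_\alpha(s)=-\int_s^\infty e^{(s-s')(\cL-i/2)}\Pi_{i/2}\widetilde S_\alpha\,ds'.
\]
The complementary part of $H_\alpha$ is given by the forward Duhamel formula. Since $0<b_i<2b$, Fubini's theorem bounds $\int e^{b_is}|H_\alpha|_{j_i,3}\,ds$. Lemma \ref{lem:spec}(b) then raises the weight from $3$ to $4$.

Any other choice of $\Lambda_\alpha$ adds to $H_\alpha$ a term bounded below by a negative power of $s$ for large $s$. This proves uniqueness, and the last two assertions follow from it.
\end{proof}

The integrals in \eqref{eq:LP} have uniformly small tails. The same induction therefore shows that $\Lambda$ is continuous in the following sense. Suppose $\bH^0$ converges, and $\bS$ and $\cK$ converge locally uniformly in $s$, with uniform bounds in \eqref{eq:K} and on the right side of \eqref{eq:Lambda}. Then $\Lambda$ converges.

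\subsection{Closure of the Bootstrap}
Let $g$ be the maximal solution of \eqref{eq:g} in $[0,1)$ with a nonnegative datum in $\cS$. Suppose its lifespan $t_*$ is less than $1$. On $[0,t_*]$ the change of variables \eqref{eq:ansatz} and its inverse have bounded derivatives, so a bound on $E$ would bound $\norm f_{2d,3}$. By Lemma \ref{lem:lwp}, $\cZ(t)\to\infty$ as $t\to t_*$. In all cases, therefore, the truncated forcing
\[
\bS^\sharp=\chi\big(\ep^{-1/2}\cZ\big)\,\bS,
\]
extended by zero, is defined for all $s\ge0$. From \eqref{eq:S} and $ds=dt/\tau$,
\begin{equation}\label{eq:Ssharp}
\int_0^\infty e^{3bs/2}|\bS^\sharp|_3\,ds\lesssim\ep.
\end{equation}
Moreover $\bS^\sharp$ depends continuously on the datum in $\cS$, locally uniformly in $s$. On compact subintervals of the lifespan this follows from Lemma \ref{lem:lwp}. If $\cZ$ exceeds $2\ep^{1/2}$ at some time, then it does so for nearby data too, and all these forcings vanish from that time on.

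\begin{lemma}\label{lem:close}
Let $\ep$ be small. Suppose $\norm{h(0)}_{N,3}\le\ep^{2/3}$ and $\Lambda(\bH(0),\bS^\sharp)=0$. Then $g$ exists on $[0,1)$, and $\cZ\lesssim\ep+\norm{h(0)}_{N,3}$ there.
\end{lemma}

\begin{proof}
Assumption \eqref{eq:boot} holds strictly at $t=0$. On any interval $[0,t_1]$ where it holds, $\bS=\bS^\sharp$. So on that interval $\bH$ agrees with the decaying solution of Lemma \ref{lem:Lambda}. By \eqref{eq:Lambda} and \eqref{eq:Ssharp},
\[
\int_0^{t_1}\tau^{-1-5b/4}|\bH|_3\,dt\lesssim\ep+\norm{h(0)}_{N,3}.
\]
Integrate \eqref{eq:energy}, and note that $\int_0^{t_1}(\ep+E)\cD\,dt\lesssim\ep$. We get $\cZ(t_1)\lesssim\ep+\norm{h(0)}_{N,3}$, which is less than $\frac12\ep^{1/2}$ for small $\ep$. By continuity, \eqref{eq:boot} holds throughout the lifespan. Since $\cZ$ stays bounded, the solution exists on $[0,1)$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

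\subsection{Choice of the Correction}
The map $\Lambda(\cdot,0)$ is bounded and onto the finite-dimensional space $\cU$. By density it has a linear right inverse $p\mapsto(\xi_\alpha(p))_{|\alpha|\le N_0}$ with $\xi_\alpha(p)\in C_c^\infty(\R^d)$. Set
\[
\Xi_p(a,\zeta)=\chi(a)\sum_{|\alpha|\le N_0}\frac{a^\alpha}{\alpha!}\xi_\alpha(p)(\zeta),\qquad\mathcal V=\{\Xi_p:p\in\cU\}.
\]
Fix $g_0$ as in \eqref{eq:data}. Since $N\ge2d$, we have $\norm{g_0-\bar g_0}_{L^\infty}\lesssim\ep$. The function $\bar g_0$ has a positive lower bound on a compact set containing the supports of all $\Xi_p$. So $g_0+\Xi_p\ge0$ for $|p|\le\ep^{3/4}$ and $\ep$ small.

Solve \eqref{eq:g} with this datum, and let $\mathcal F(p)=\Lambda(\bH(0),\bS^\sharp)$. The map $\mathcal F$ is continuous, and \eqref{eq:Lambda} and \eqref{eq:Ssharp} give
\begin{equation}\label{eq:F}
\mathcal F(p)=p+O(\ep).
\end{equation}
Thus $p\mapsto p-\mathcal F(p)$ maps the ball $|p|\le\ep^{3/4}$ into itself. By Brouwer's theorem $\mathcal F$ has a zero, and this zero satisfies $|p|\lesssim\ep$. Take $\Xi=\Xi_p$. Lemma \ref{lem:close} and \eqref{eq:sob} show that the solution exists on $[0,1)$ and satisfies
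\begin{equation}\label{eq:final}
|D^\gamma(g-\bar g)|_3\lesssim\ep\,r^{7b/8}\qquad\text{for }|\gamma|\le N-d.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:conclude}
Since $\bar g$ has unit mass and zero momentum, \eqref{eq:ansatz} gives
\[
\rho\circ X=J^{-1}\Big(1+\int h\,d\zeta\Big),\qquad u\circ X=U+\ep\,\frac{\int\zeta h\,d\zeta}{1+\int h\,d\zeta}.
\]
By \eqref{eq:final} and $d\ge2$,
\begin{equation}\label{eq:macro}
\rho\circ X=J^{-1}\big(1+O(\ep r^{7b/8})\big),\qquad u\circ X=U+O(\ep^2r),\qquad|\nabla_a(u\circ X)|\lesssim1.
\end{equation}

\begin{enumerate}[label=(\roman*)]
\item \textbf{(Lifespan).} The solution exists on $[0,1)$. It cannot be continued, because $\rho(t,0)\asymp\tau^{-d}$.

\item \textbf{(Single blowup point).} By \eqref{eq:geom}, $r$ is bounded below on $|x|\ge x_0$. There the change of variables has bounded derivatives. Since $N-d\ge d+1$, the claim follows from \eqref{eq:gbar-bounds}, \eqref{eq:final} and the embedding $W^{d,1}\subset L^\infty$ in velocity.

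\item \textbf{(Density and temperature).} The bounds on $\rho$ follow from \eqref{eq:macro}, \eqref{eq:coef} and \eqref{eq:geom}. Likewise $\Theta\circ X\lesssim\ep^2\int|\zeta|^2g\,d\zeta\lesssim\ep^2r^{2d-2}$.

\item \textbf{(Convergence to the Burgers profile).} Let $y$ be bounded and $X(t,a)=\tau^{3/2}y$. By \eqref{eq:geom}, $r\asymp\tau$, so $z=a/\sqrt\tau$ is bounded. The Taylor expansion of $U$ gives
\[
y=z+\cC(z)+O(\sqrt\tau),\qquad\tau^{-1/2}U(a)=-z+O(\tau),\qquad\tau^{-1}A=I+\nabla\cC(z)+O(\sqrt\tau).
\]
By \eqref{eq:Psi}, $z=-\Psi(y)+O(\sqrt\tau)$ and $\tau A^{-1}=-\nabla\Psi(y)+O(\sqrt\tau)$. Both limits now follow from \eqref{eq:macro}.

\item \textbf{(Convergence to the cooling state).} Since $X(t,0)=0$ and $U(0)=0$,
\[
\ep^d\tau^{d^2}f(t,0,\ep\tau^{d-1}w)=G(w)+D^0h(t,0,w).
\]
By \eqref{eq:final}, the last term tends to zero in $W^{d,1}\subset L^1\cap L^\infty$.

\item \textbf{(H\"older regularity).} By \eqref{eq:macro}, \eqref{eq:coef} and \eqref{eq:geom}, $|\nabla_xu|\lesssim r^{-1}\lesssim|x|^{-2/3}$. Integrating along segments gives the uniform $C^{1/3}$ bound. Fix $y\ne0$. By (iv), $|u(t,\tau^{3/2}y)-u(t,0)|\asymp\tau^{1/2}$ for small $\tau$, so no higher H\"older norm stays bounded. \qed
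\end{enumerate}

\subsection{Proof of Corollary \ref{cor:open}}
Now the solution $f$ is fixed, and we vary the transformation. By uniqueness, $f$ keeps its cubic symmetry. By \eqref{eq:modes}, \eqref{eq:rank} and $N_0\ge2d$, an element $p\in\cU$ is the list of Taylor coefficients at $a=0$ of a function
\begin{equation}\label{eq:pform}
-p_0\big(G+\dv(\zeta G)\big)+P(a)\cdot\nabla G,
\end{equation}
where $p_0\in\R$ and $P$ is a polynomial vector field of degree at most $2d$. Let $\cU_{\rm sym}$ be the subspace with cubic symmetry. For $p\in\cU_{\rm sym}$, the field $P$ is odd and $\nabla P(0)$ is a multiple of $I$.

For $p\in\cU_{\rm sym}$ with $|p|\le\ep^{3/4}$, define the modulation parameters by
\[
\mu=1+p_0,\qquad T^{-1}I=I-\ep\nabla P(0),\qquad U_p=T\,(U+\ep\chi P).
\]
Then $T=1+O(\ep|p|)$ and $\nabla U_p+I=TW+O(\ep[a]^2)$. So the fields $U_p$ are uniformly focusing and have cubic symmetry. We apply Sections \ref{sec:approx}--\ref{sec:close} to $f_{T,\mu}$, with field $U_p$ and Knudsen number $\ep/\mu$. By the last assertion of Lemma \ref{lem:gbar}, all constants can be chosen independently of $p$ and $\ep$.

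By \eqref{eq:symm} and \eqref{eq:ansatz}, the new initial datum is
\[
g(0,a,\zeta)=\mu^{-1}(\mu T)^{-d}\,g_0\Big(a,\ \chi P(a)+\frac{\zeta}{\mu T}\Big).
\]
This transformation is bounded for the norm $\norm\cdot_{N,3}$, so $g_0-G$ contributes $O(\ep)$. We expand the contribution of $G$ in $p$ and use $|p|^2\le\ep$. In the norm $\norm\cdot_{N,3}$ this gives
\[
h(0)=-p_0\big(G+\dv(\zeta G)\big)+\chi P\cdot\nabla G+O(\ep).
\]
Comparing with \eqref{eq:pform}, we see that $\bH(0)=p+O(\ep)$.

The map $\Lambda$ now depends on $p$ through $\cK$, but $\Lambda(\cdot,0)$ is always the identity on $\cU$. So $\mathcal F(p)=\Lambda(\bH(0),\bS^\sharp)$ again satisfies \eqref{eq:F}. It is continuous, because $g$, $\bar g$ and $\cK$ depend continuously on $p$ on compact time intervals. It takes values in $\cU_{\rm sym}$, by the uniqueness in Lemma \ref{lem:Lambda} and the symmetry of \eqref{eq:jets}.

Brouwer's theorem gives a zero $p=O(\ep)$. Lemma \ref{lem:close} then yields \eqref{eq:final}, and Section \ref{sec:conclude} applies with $U_*=U_p$. \qed

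\subsection{Scope of the Construction}
We do not prove stability without symmetry. A generic perturbation of $U$ makes the Burgers flow focus first in a single direction. Heuristically the density then grows only like $\tau^{-1}$ and the thermal speed does not decay, so the Burgers description should fail before the singular time. For $\rc<\rc_*$ we do not compute the dimension of $\mathcal V$, which depends on the spectrum of $\cL$.

In \eqref{eq:Q} the scattering is isotropic. This is the true hard sphere law for $d=3$, while hard disks have a different angular density. The proof of Theorem \ref{thm:main} uses the angular density only through $\kappa>0$ in \eqref{eq:loss} and through Theorem \ref{thm:MM}(a). It therefore applies to hard disks provided that a positive Schwartz solution of \eqref{eq:G} exists for them.

\appendix
\section{Toolbox}

\subsection{Collision Estimates}
The operator $Q$ commutes with translations, so it obeys Leibniz's rule in $v$.

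\begin{lemma}\label{lem:Q}
Let $k\ge2$.
\begin{enumerate}[label=(\alph*)]
\item $|Q(g,h)|_k\lesssim|g|_{k+1}|h|_1+|g|_1|h|_{k+1}$.
\item If $g\ge0$, then $\int Q(g,g)\jb v^k\,dv\le C|g|_2|g|_k$, with $C=0$ for $k=2$. If $g$ also has unit mass and zero momentum, one may add $C'-c|g|_{k+1}$ to the right side.
\item If $g\ge0$, then
\[
\int2Q(g,h)\sgn(h)\jb v^k\,dv\le C\big(|g|_3|h|_{k-1}+|g|_{k+1}|h|_1\big).
\]
If $g$ also has unit mass and zero momentum, one may add $-c|h|_{k+1}$ to the right side.
\end{enumerate}
Apart from the added terms, these bounds hold uniformly in $R$ when $|v-v_*|$ is replaced by $\min\{|v-v_*|,R\}$ in the integrand of \eqref{eq:Q}.
\end{lemma}

\begin{proof}
Let $\mathcal E=\jb v^2+\jb{v_*}^2$. Collisions do not increase energy, so $\jb{v'}^2$ and $\jb{v_*'}^2$ are at most $\mathcal E$. By \eqref{eq:loss},
\begin{equation}\label{eq:povzner}
\int\big(\jb{v'}^k+\jb{v_*'}^k\big)\,d\sigma\le\mathcal E^{k/2-1}\big(\mathcal E-\kappa|v-v_*|^2\big)\le\mathcal E^{k/2}-\kappa\jb v^{k-2}|v-v_*|^2.
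\end{equation}
Together with $|v-v_*|\le\jb v\jb{v_*}$, this gives (a).

For $k=2$, the first bound in (b) is \eqref{eq:loss}. For integers $k\ge3$, which are all we use, it follows from
\[
\mathcal E^{k/2}-\jb v^k-\jb{v_*}^k\lesssim\jb v^{k-2}\jb{v_*}^2+\jb v^2\jb{v_*}^{k-2}
\]
and H\"older's inequality $|g|_3|g|_{k-1}\le|g|_2|g|_k$.

The integral in (c) is at most
\[
\iiint|h(v)|\,g(v_*)\,|v-v_*|\big(\jb{v'}^k+\jb{v_*'}^k-\jb v^k+\jb{v_*}^k\big)\,d\sigma\,dv\,dv_*.
\]
We conclude with \eqref{eq:povzner} and $\mathcal E^{k/2}-\jb v^k\lesssim\jb v^{k-2}\jb{v_*}^2+\jb{v_*}^k$.

If $g$ has unit mass and zero momentum, Jensen's inequality gives $\int g(v_*)|v-v_*|^3\,dv_*\ge|v|^3\ge c\jb v^3-1$. The last term of \eqref{eq:povzner} then produces the negative terms in (b) and (c).
\end{proof}

\subsection{Local Theory}
\begin{lemma}\label{lem:lwp}
For $0\le f_0\in\cS$, equation \eqref{eq:boltz} has a unique maximal nonnegative solution $f\in C^1([0,t_*);\cS)$. If $t_*<\infty$, then $\norm f_{2d,3}$ is unbounded. The solution depends continuously on $f_0\in\cS$ on compact subintervals of $[0,t_*)$.

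Similarly, \eqref{eq:gbar} has a unique nonnegative solution in $\cS$ on $[0,1)$, depending continuously on $U$. The linear equation in Lemma \ref{lem:spec}(b) is uniquely solvable in the Schwartz class.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\ep$. Truncate the kernel at $R$. The truncated operator is a bounded bilinear map for each norm $\norm\cdot_{n,k}$ with $n\ge2d$. So Picard iteration gives a local solution. It is nonnegative, as one sees by adding a large multiple of $f$ to both sides before iterating.

Let $Y=\sum_{|\gamma|\le d}\sup_x|\partial^\gamma f|_3\lesssim\norm f_{2d,3}$ and $k\ge3$. Lemma \ref{lem:Q}(b) gives $\frac d{dt}\norm f_{0,k}\lesssim Y\norm f_{0,k}$. For $1\le|\gamma|\le n$, use Lemma \ref{lem:Q}(c) on $2Q(f,\partial^\gamma f)$ and (a) on the other terms of $\partial^\gamma Q(f,f)$. Besides $Y\norm f_{n,k}$, this produces the integrals
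\[
\int|\partial^{\gamma'}f|_{k+1}|\partial^{\gamma''}f|_1\,dx,\qquad\gamma'+\gamma''=\gamma,\quad\gamma''\ne0.
\]
If $|\gamma''|\le d$, bound the second factor by $Y$. Otherwise $|\gamma'|+d\le n-1$, and the first factor is bounded by $C\norm f_{n-1,k+1}$. The commutator with $v\cdot\nabla_x$ costs $C\norm f_{n,k}$. Hence, uniformly in $R$,
\begin{equation}\label{eq:tame}
\frac d{dt}\norm f_{n,k}\lesssim\big(1+Y+\norm f_{n-1,k+1}\big)\norm f_{n,k}+Y\norm f_{n-1,k+1}.
\end{equation}
Thus $Z=\sum_{n\le2d}\norm f_{n,2d+3-n}$ obeys $Z'\lesssim Z+Z^2$, and the existence time does not depend on $R$. By induction on $n$, all norms stay bounded as long as $Y$ does. The Arzel\`a--Ascoli theorem gives a solution as $R\to\infty$. The same induction gives the continuation criterion.

For two nonnegative solutions, $Q(f,f)-Q(\tilde f,\tilde f)=Q(f+\tilde f,f-\tilde f)$. Lemma \ref{lem:Q}(c) gives
\[
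\frac d{dt}\norm{f-\tilde f}_{0,2}\lesssim\sup_x|f+\tilde f|_3\,\norm{f-\tilde f}_{0,2}.
\]
This proves uniqueness. With \eqref{eq:tame} and interpolation it proves continuous dependence on short intervals, and then on compact ones by iteration.

For \eqref{eq:gbar} we argue in the same way at each fixed $a$, on compact subintervals of $[0,1)$. Lemma \ref{lem:Q}(b) bounds the second moment first and then all others. Derivatives in $\zeta$ and difference quotients in $a$ solve linear equations whose sources have lower order for $\prec$. They are bounded by induction as in \eqref{eq:rough}, so the solution is global and smooth in $a$. Differences of solutions for two fields $U$ are treated like difference quotients. The linear equation needs only Lemma \ref{lem:Q}(a),(c) and the same truncation.
\end{proof}

\section{Properties of the Burgers Flow}\label{app:flow}
By \eqref{eq:focus}, $|A|\lesssim r$ and $\xi\cdot A\xi\gtrsim(\tau+t[a]^2)|\xi|^2\gtrsim r|\xi|^2$. Hence $|A^{-1}|\lesssim r^{-1}$ and $J\asymp r^d$. The lift of $X(t,\cdot)$ to $\R^d$ is strongly monotone and commutes with lattice translations, so $X(t,\cdot)$ is a diffeomorphism of $\T^d$.

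Since $W$ vanishes to second order at $0$ and $r\lesssim1$, we have $|\partial^\alpha_aA|\lesssim r^{1-|\alpha|/2}$ for all $\alpha$. Differentiating $A^{-1}$ and $J^{-1}$ gives \eqref{eq:coef}. Next, $A=rI+O([a]^2)$ gives $rA^{-1}=I+O(\eta)$. Since $\nabla U=-I+O(\eta)$, the first part of \eqref{eq:geom} follows.

Suppose that the lift satisfies $X(t,a)\in[-\pi,\pi]^d$. The lift is uniformly Lipschitz and fixes the lattice points. So $a$ is bounded and stays away from the nonzero lattice points, and $[a]\asymp|a|$. Integrating $A$ along the segment from $0$ to $a$ gives $|X|\asymp|a|(\tau+|a|^2)$. This is the second part of \eqref{eq:geom}.

It remains to check \eqref{eq:example}. Expanding the product gives $\varphi=3-\frac12|a|^2+\frac1{24}|a|^4+O(|a|^6)$. This yields $\cC$ and the upper bound in \eqref{eq:focus}. Also $\varphi=\sum_nc_n\cos(n\cdot a)$, where $n$ ranges over $\{-1,0,1\}^d$ and every $c_n$ is positive. Therefore
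\[
\xi\cdot W(a)\xi=\sum_nc_n(n\cdot\xi)^2\big(1-\cos(n\cdot a)\big).
\]
Take $a\in[-\pi,\pi]^d$ and $i$ with $|a_i|$ maximal. The term $n=e_i$ controls $|a|^2\xi_i^2$. For $j\ne i$, at least one of $a_j$ and $a_i+a_j$ is at distance $\ge|a_i|/2$ from $2\pi\mathbb Z$. So the terms $n=e_j$ and $n=e_i+e_j$ control either $|a|^2\xi_j^2$ or $|a|^2(\xi_i+\xi_j)^2$. This proves the lower bound.

\section{Evolution Equations for the Derivatives}
The operator $\cT_0+\ep\cT_1$ is in divergence form. For a positive weight $m(t,a,\zeta)$,
\begin{equation}\label{eq:L1id}
\frac d{dt}\iint|F|m=\iint|F|\big(\partial_t-M\zeta\cdot\nabla_\zeta+\ep A^{-1}\zeta\cdot\nabla_a\big)m+\iint m\sgn(F)\,(\cT_0+\ep\cT_1)F,
\end{equation}
with integrals in $(a,\zeta)$. For $\ep=0$ the identity holds at each fixed $a$. With $w=\zeta/r^{d-1}$, \eqref{eq:coef} gives
\begin{equation}\label{eq:wder}
r\big|(\partial_t-M\zeta\cdot\nabla_\zeta)\jb w^k\big|\lesssim\jb w^k.
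\end{equation}
A term $F$ in the equation for $\partial^\gamma h$ contributes to $r\partial_t|D^\gamma h|_k$ at most
\[
\{F\}:=r^{1+|\alpha|/2+(d-1)|\beta|}\int|F|\jb w^k\,d\zeta.
\]
We use two rules. By \eqref{eq:coef}, an $a$-derivative on a coefficient costs $r^{-1/2}$. A factor $\zeta$ costs $r^{d-1}\jb w$.

\paragraph*{(The drift).} Leibniz's rule gives
\[
\cT_0\partial^\gamma h=\partial^\gamma\cT_0h+\sum_{i,j}\beta_jM_{ij}\,\partial_a^\alpha\partial_\zeta^{\beta-e_j+e_i}h+\sum_{0\ne\alpha'\le\alpha}\binom{\alpha}{\alpha'}\partial_\zeta^\beta\dv_\zeta\big(\partial_a^{\alpha'}M\,\zeta\,\partial_a^{\alpha-\alpha'}h\big).
\]
In the last sum $h$ loses at least one $a$-derivative and gains at most one $\zeta$-derivative. Using $rM=-I+O(\eta)$ in the first sum, we obtain
\begin{equation}\label{eq:C1}
\begin{gathered}
\cT_0\partial^\gamma h=\partial^\gamma\cT_0h-\frac{|\beta|}r\partial^\gamma h+F,\\
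\{F\}\lesssim\eta\sum_{|\beta'|=|\beta|}|D^{(\alpha,\beta')}h|_k+\sum_{\gamma'\prec\gamma}|D^{\gamma'}h|_{k+1}.
\end{gathered}
\end{equation}

\paragraph*{(Thermal transport).} In self-similar units, $r\cT_1$ carries the factor $r\cdot r^{-1}\cdot r^{d-1}\cdot r^{-1/2}=r^{d-3/2}$. This is $O(r^{1/2})$ because $d\ge2$. Hence
\begin{equation}\label{eq:C2}
\begin{aligned}
\{\partial^\gamma\cT_1h\}&\lesssim r^{1/2}\sum_{|\gamma'|\le|\gamma|+1}|D^{\gamma'}h|_{k+1},\\
\{\partial^\gamma\cT_1h-\cT_1\partial^\gamma h\}&\lesssim r^{1/2}\sum_{|\gamma'|\le|\gamma|}|D^{\gamma'}h|_{k+1}.
\end{aligned}
\end{equation}

\paragraph*{(Collisions).} We have $|\zeta-\zeta_*|=r^{d-1}|w-w_*|$ and $r^dJ^{-1}\asymp1$. For $(\alpha_0,0)+\gamma'+\gamma''=\gamma$, Lemma \ref{lem:Q}(a) gives
\begin{equation}\label{eq:C3}
\big\{\partial_a^{\alpha_0}(J^{-1})\,Q(\partial^{\gamma'}g,\partial^{\gamma''}h)\big\}\lesssim|D^{\gamma'}g|_{k+1}|D^{\gamma''}h|_1+|D^{\gamma'}g|_1|D^{\gamma''}h|_{k+1}.
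\end{equation}
Finally, $\bar g$ is nonnegative with unit mass and zero momentum. So Lemma \ref{lem:Q}(c) gives
\begin{equation}\label{eq:coerc}
\begin{aligned}
r^{1+|\alpha|/2+(d-1)|\beta|}\int2J^{-1}&Q(\bar g,\partial^\gamma h)\sgn(\partial^\gamma h)\jb w^k\,d\zeta\\
&\le C|D^0\bar g|_{k+1}|D^\gamma h|_k-c|D^\gamma h|_{k+1},
\end{aligned}
\end{equation}
with $C$ and $c>0$ independent of $\gamma$.

\end{document}
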